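\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Disc}{\mathbb{B}}
\newcommand{\Ring}{\mathbb{A}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Hilb}{\mathcal{H}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\rate}{\mathcal{E}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\op}{\operatorname}

\begin{document}

\title{Topological entanglement entropy of the Laughlin state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
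We prove the Kitaev--Preskill formula for the Laughlin wave function at filling $1/3$. The von Neumann entropy of a large smooth domain is a positive multiple of its perimeter, minus $\ln\sqrt3$ for each boundary component, up to an error which tends to zero. A corner adds a function of its angle. In particular, the Kitaev--Preskill and Levin--Wen combinations of entropies converge to their predicted values. The proof starts from the recently established spectral gap of Haldane's pseudopotential.
\end{abstract}

In a gapped two-dimensional system, the entanglement entropy of a disc with large perimeter $L$ is expected to be $\alpha L-\gamma+\op{o}(1)$. The slope $\alpha$ depends on microscopic details. The constant $\gamma$ is the topological entanglement entropy. According to Kitaev and Preskill \cite{KP} and Levin and Wen \cite{LW}, it is the logarithm of the total quantum dimension of the anyons. The basic example is Laughlin's fractional quantum Hall state \cite{La}, for which the prediction is $\gamma=\ln\sqrt3$. This value is supported by numerical work \cite{HZS}, \cite{ZM} and by conformal field theory under a screening hypothesis \cite{DRR}. A proof is proposed as a long-term goal in \cite{ES}.

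For integer quantum Hall states, the entropy is a spectral function of a Toeplitz operator. Charles and Estienne \cite{CE} obtained the leading term in this way, see also \cite{LSS}. For interacting systems, the general results are inequalities. Unique gapped ground states on the square lattice have entropy at most a multiple of the perimeter \cite{OA3}. States obtained from fixed-point models by circuits of bounded depth have $\gamma$ at least the predicted value \cite{KLLRS}. Rigorous entanglement estimates for the Laughlin state are available on thin cylinders \cite{SW}.

In this paper we prove the whole formula for the Laughlin state in the plane. There are three obstacles. The entropy is no longer determined by a one-particle operator. The constant has to be extracted from behind a divergent term whose coefficient is unknown. Finally, the formula is false for some gapped states: long-range conditional correlations along the cut may add a spurious constant \cite{ZH}, \cite{WDC}, which has motivated other definitions of $\gamma$ \cite{KKR}. We exclude such a constant by using the continuous symmetries of the Landau level to bend the cut.

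The main external input is the spectral gap proved in \cite{OA1}, see also \cite{Gao}, \cite{SK}. Several ideas in the proof have earlier sources. The splitting of the zero modes according to the occupation of one orbital, with a gapped and local change of flux, appears on the sphere in \cite{OA2}. We need other estimates on it, and prove them in the plane. The identification of $\gamma$ by gluing reduced states on an annulus follows \cite{KFM} and \cite{SKK}, where exact entropy identities are taken as axioms. The mixing argument for the lower bound is the one of \cite{KLLRS}.

\section{Statements of the results}

\subsection{Entanglement entropy of the Laughlin state}

Let $\Hilb\subset L^2(\C)$ be the lowest Landau level. It has the orthonormal basis of {\em orbitals} $e_k(z)=(\pi k!)^{-1/2}z^ke^{-|z|^2/2}$, $k\geqslant0$. The Laughlin state $\Psi_N$ is the unit vector of $\bigwedge^N\Hilb$ proportional to
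$$\prod_{i<j}(z_i-z_j)^3\;e^{-\sum|z_i|^2/2}.$$
Its particles fill the disc of radius $\sqrt{3N}$. For a measurable set $A\subset\C$, the Fock space of $L^2(\C)$ is the tensor product of those of $L^2(A)$ and $L^2(A^c)$. We denote by $S_N(A)$ the von Neumann entropy of the reduced state of $\Psi_N$ on the first factor.

We call {\em polygon} a Jordan domain bounded by finitely many smooth arcs, which meet at angles in $(0,2\pi)$. The sides may be curved and there may be no corner. A {\em regular domain} is a bounded open set whose boundary consists of finitely many disjoint curves of this kind, and which lies on one side of each.

\begin{theo}\label{theo:main}
There exist $\alpha>0$ and a $\mathcal C^1$ function $a:(0,2\pi)\to\R$, with $a(\pi)=0$ and $a(2\pi-\theta)=a(\theta)$, such that the following holds. Let $\Omega$ be a regular domain whose closure lies in the open unit disc. Denote by $|\partial\Omega|$ its perimeter, by $\theta_i$ its angles and by $b$ the number of its boundary components. Then, as $N\to\infty$,
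\begin{equation}\label{eq:main}
S_N\bigl(\sqrt{3N}\,\Omega\bigr)=\alpha\sqrt{3N}\,|\partial\Omega|-\sum_ia(\theta_i)-b\ln\sqrt3+\op{o}(1).
\end{equation}
\end{theo}

This is the form expected in the physics literature, including the corner terms \cite{SFLW}. Both usual definitions of the topological entanglement entropy follow. We write $AB$ for a union, and $s_N(A)=S_N(\sqrt{3N}A)$.

\begin{cor}\label{cor:KP}
Let all the sets below be relatively compact in the unit disc.
\begin{enumerate}
\item If three radii cut a disc into sectors $A$, $B$, $C$, then
\begin{multline*}
s_N(A)+s_N(B)+s_N(C)-s_N(AB)-s_N(BC)-s_N(AC)\\+s_N(ABC)\longrightarrow-\ln\sqrt3 .
\end{multline*}
\item If four radii cut an annulus into consecutive sectors $A$, $B'$, $C$, $B''$, and $B=B'B''$, then
$$s_N(AB)+s_N(BC)-s_N(B)-s_N(ABC)\longrightarrow\ln3 .$$
\end{enumerate}
The same holds for the images of these partitions by a diffeomorphism.
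\end{cor}

\subsection{The infinite system}

Most of the proof takes place in infinite volume. For a closed subspace $E$ of $L^2(\C)$, let $\A(E)$ be the $C^*$-algebra generated by the annihilation operators $c(f)$, $f\in E$. We set $\A(A)=\A(L^2(A))$.

\begin{theo}\label{theo:limit}
There is a pure state $\om$ of $\A(\C)$, invariant under rotations and magnetic translations, such that for every $\ep>0$
$$|\langle\Psi_N,O\Psi_N\rangle-\om(O)|=\bigo(N^{-\infty})\|O\|,$$
uniformly for $O\in\A(\{|z|<(1-\ep)\sqrt{3N}\})$.
\end{theo}

\begin{rem}
We do not compute $\alpha$ or the function $a$, and we obtain no rate for the remainder in (\ref{eq:main}). We consider only the filling $1/3$, which is the one covered by the gap theorem of \cite{OA1}.
\qed\end{rem}

Here is an outline of the proof. In Section \ref{sec:zero}, we label the zero modes of the pseudopotential by words in two isometries. One inserts a quasi-hole at the origin, the other an electron. These isometries propagate information at a controlled radial speed, and this leads to Theorem \ref{theo:limit} in Section \ref{sec:limit}.

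In Section \ref{sec:flows}, we show that an area-preserving flow acts on $\om$ as a local Hamiltonian, whose size is the strain of the flow. When a curve of size $R$ is bent without being stretched, the terms which cross it have bounded total size. The entropy can therefore be followed to within $\op{o}(1)$, and it changes only through the angles. In Section \ref{sec:asymp}, we join two domains by a neck, which changes the entropy by a constant $\gamma$. So the entropy satisfies Cauchy's functional equation up to $\op{o}(1)$. This gives (\ref{eq:main}) with $\gamma$ in place of $\ln\sqrt3$.

In Section \ref{sec:gamma}, we show that a state which looks like $\om$ on each half of an annulus is a mixture of three states, labelled by the length of a word modulo $3$. We deduce that $2\gamma=\ln3$.

\section{Locality and entropy}\label{sec:prelim}

\subsection{Local operators}

The letter $R$ denotes a large length, and a quantity is {\em negligible} if it is $\bigo(R^{-\infty})$. We write $\langle x\rangle=1+|x|$, and $\Disc(x,r)$ for a disc. Let $\Pi$ be the projector onto $\Hilb$, $c_k=c(e_k)$ and $\B=\A(\Hilb)$. The algebra $\B(k<\rho)$ is generated by the $c_k$ with $k<\rho$, and similarly for other ranges. The magnetic translates of $e_0$ and $e_1$ to $x$ are denoted by $f_x$ and $f'_x$, so that $\Pi=\pi^{-1}\int|f_x\rangle\langle f_x|\,dx$. We use the usual second quantizations $\Ga(T)$ and $\dG(T)$. An operator is {\em neutral} if it commutes with the particle number. All our states are gauge invariant, so their norm distances can be tested on neutral operators. Tensor products are graded.

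A contraction $G:E\to E'$ induces a unital completely positive map $\A(E)\to\A(E')$, which replaces $f$ by $Gf$ in normally ordered monomials. To define it, complete $G$ into an isometry with $(1-G^*G)^{1/2}$ and leave the added modes empty. Taking $G=\Pi$, we regard states of $\B$ as states of $\A(\C)$. Since $\|\Ga(G)-\Ga(G')\|\leqslant\|G-G'\|_1$, the maps induced by two contractions are at distance at most $C\op{tr}|G-G'|^{1/2}$. Now the kernel of $\Pi$ has Gaussian decay, and $e_k$ has Gaussian decay away from the circle $|z|^2=k$. So we may replace a centered disc, its exterior or a ring by the corresponding orbitals, and conversely, with a negligible error if we leave a margin of width $R^{\ep}$. We do this without further comment.

An operator $O$ is {\em local at $x$ with size $\delta$} if $\|O\|\leqslant C\delta$ and
$$\op{dist}\bigl(O,\A(\Disc(x,r))\bigr)\leqslant C_p\,\delta\,r^{-p},\qquad\forall\,r\geqslant1,\ \forall\,p.$$
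For a family of operators, the constants have to be uniform. When $O\in\B$, the approximation can be taken in $\A(E)$, with $E\subset L^2(\Disc(x,r))$ of dimension $\bigo(r^2)$. Indeed, apply the map induced by $\Pi$ to an approximation of radius $r/4$, keep the first $r^2/4$ orbitals centered at $x$, and cut them off.

A {\em local Hamiltonian} is an integral $\int K_x\,dx$ of neutral self-adjoint operators, $K_x$ being local at $x$ with bounded size. It may depend on time. We use the Lieb--Robinson bound in the following form.

\begin{itemize}
\item[(LR)] Let $O\in\A(Y)$, let $Y^r$ be the $r$-neighborhood of $Y$ and let $|t|\leqslant r^{1/4}$. Up to an error $C_p|Y^r|r^{-p}\|O\|$, the evolution of $O$ at time $t$ may be computed with the terms centered in $Y^{r/2}$ only, truncated to $Y^r$.
\end{itemize}
To obtain it, truncate all terms at range $r^{1/2}$, apply the finite-range bound \cite{NSY} with unit squares as sites, and restore the tails by Duhamel's formula. That bound uses only graded commutativity and the norms of the terms, so the infinite dimension of the sites is harmless.

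We also need quasi-adiabatic continuation \cite{HW}, \cite{BMNS}. Let $H$ be a local Hamiltonian with spectrum in $\{0\}\cup[\Delta,\infty)$, and let $P$ be the projector onto its kernel. Fix a real even Schwartz function $w$ of integral $1$, whose Fourier transform is supported in $(-\Delta,\Delta)$. Let $w_1$ be the odd function equal to $-\int_t^\infty w$ for $t>0$. Set
$$\widetilde O=\int w(t)\,e^{itH}Oe^{-itH}dt,\qquad\mathcal I(O)=\int w_1(t)\,e^{itH}Oe^{-itH}dt.$$
Both maps preserve locality by (LR), and
\begin{equation}\label{eq:filter}
\begin{gathered}
\widetilde OP=P\widetilde O=POP,\qquad O-\widetilde O=\mathcal I(i[H,O]),\\
\mathcal I(O)P=-iH^{-1}(1-P)OP.
\end{gathered}
\end{equation}
For a $\mathcal C^1$ family $H_s$ with a uniform gap, the evolution generated by $\mathcal I(\partial_sH_s)$ maps $\ker H_0$ onto $\ker H_s$.

\subsection{Entropy}

We write $S(X|Y)=S(XY)-S(Y)$, $I(X:Y)=S(X)-S(X|Y)$ and $I(X:Z|Y)=S(X|Y)-S(X|YZ)$. For unbounded $Y$, $S(X|Y)$ is the decreasing limit over the bounded parts of $Y$. Strong subadditivity and data processing hold for even fermionic states \cite{AM}.

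Let $\lambda_1\geqslant\lambda_2\geqslant\dots$ be the eigenvalues of the one-particle density matrix on $X$. By subadditivity, $S(X)\leqslant\sum\eta(\lambda_j)$, where $\eta$ is the binary entropy. For a state of $\B$, the $\lambda_j$ are bounded by the eigenvalues of the Toeplitz operator $\Pi1_X\Pi$. These are at most $|X|$. When $X\subset\Disc(0,R)$, they are $\bigo(j^{-\infty})$ for $j>2R^2$. So $S(X)$ is finite, and
\begin{equation}\label{eq:small}
S(X)=\bigo(|X|^{3/4})\qquad\text{for $X$ in a disc of fixed radius.}
\end{equation}
Adding or removing a set $X$ changes an entropy by at most $S(X)$, and a conditional entropy by at most $2S(X)$.

If two states $\sigma$, $\sigma'$ are at distance at most $\ep\leqslant1/2$ on $XY$, then for every $n$
\begin{equation}\label{eq:AF}
|S(X|Y)_\sigma-S(X|Y)_{\sigma'}|\leqslant C\Bigl(n\ep+\ep|\ln\ep|+\sum_{j>n}\bigl(\sqrt{\lambda_j}+\sqrt{\smash[b]{\lambda'_j}}\bigr)\Bigr).
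\end{equation}
Indeed, the Alicki--Fannes inequality \cite{AF} applies to the span of the first $n$ eigenvectors of both density matrices, and the last sum bounds the entropy of the other modes. In particular, negligible changes of the state give negligible changes of entropy for sets of diameter $\bigo(R)$.

\section{Zero modes}\label{sec:zero}

\subsection{The pseudopotential}

For $n\geqslant1$, let $v_n$ be the unit vector proportional to $\sum_{k+l=n}(k-l)(k!\,l!)^{-1/2}e_k\wedge e_l$, and let $B_n$ be its annihilation operator. The $v_n$ span the space $\mathcal V$ of pairs with relative angular momentum $1$. Haldane's pseudopotential \cite{Ha} is the sum, over all pairs of particles, of the projector onto $\mathcal V$:
$$H=\sum_nB_n^*B_n=\op{const}\int B_x^*B_x\,dx,\qquad B_x=c(f_x)c(f'_x).$$
The second expression holds because magnetic translations act irreducibly on $\mathcal V$. The kernel $Z$ of $H$ in the Fock space of $\Hilb$ is the sum of the spaces $Z_{N,m}$, where $Z_{N,m}$ consists of the products of $\Psi_N$ by the homogeneous symmetric polynomials of degree $m$. We denote by $P$ the projector onto $Z$.

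\begin{theo}[{\cite[Section 7]{OA1}, \cite[Corollary 1.3]{Gao}}]\label{theo:gap}
On the Fock space of $\Hilb$, the spectrum of $H$ is contained in $\{0\}\cup[1/25,\infty)$.
\end{theo}

\begin{lemma}\label{lem:slow}
Let $T$ be the Toeplitz operator with symbol $\chi(z/R)$, or the diagonal operator with eigenvalues $\chi(k/R^2)$, where $\chi$ is smooth with compact support. Then $\|(1-P)\dG(T)P\|=\bigo(R^{-1})$.
\end{lemma}

\begin{proof}
We have $B_x\dG(T)P=[B_x,\dG(T)]P$. Up to sign, this commutator annihilates the pair $T^*f_x\wedge f'_x+f_x\wedge T^*f'_x$. If $\chi$ were affine, this pair would belong to $\mathcal V$. So we may subtract from $\chi$ its affine approximation at $x/R$, or at $|x|^2/R^2$. We get $\|B_x\dG(T)P\|\leqslant CR^{-2}\langle x/R\rangle^{-2}$. Square, integrate and use the gap.
\end{proof}

\subsection{Inserting flux and electrons}

For $s\in[0,3]$, let $D_s$ be diagonal with eigenvalues $((k+s)!/k!)^{1/2}$. Let $\Sigma$ be the shift $e_k\mapsto e_{k+1}$. For an integer $q$, $\Sigma^qD_q$ is the multiplication by $z^q$. Define $v_n^s$ as $v_n$, with $(k+s)!(l+s)!$ in place of $k!\,l!$, and let $H_s$ be the corresponding Hamiltonian. Its kernel is $\Ga(D_s)Z$. The Hamiltonians of this subsection preserve the particle number and the angular momentum, whose joint eigenspaces are finite dimensional.

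\begin{lemma}\label{lem:gap_s}
The $H_s$ have a uniform gap above their kernels.
\end{lemma}

\begin{proof}
Let $d(k)=\frac12\ln((k+s)!/k!)$ for real $k\geqslant M$, and extend $d$ by its tangent for $k<M$. Then $|d''|\leqslant C(k+M)^{-2}$. Define $v'_n$ by multiplying the coefficient of $e_k\wedge e_l$ in $v_n$ by $\exp(2d(n/2)-d(k)-d(l))$. The exponent is $\bigo((k-l)^2/(n+M)^2)$ if $|k-l|\leqslant n/2$, and $\bigo(n/M)$ in all cases. The coefficients of $v_n$ are $\bigo(n^{-1/4}e^{-(k-l)^2/Cn})$. So for large $M$, the $\ell^1$ norm of $v'_n-v_n$ is
$$\bigo\bigl(n^{5/4}(n+M)^{-2}+M^{-1}e^{-n/C}\bigr).$$
This bounds the norm of the corresponding annihilation operator, and the sum of the squares is $\bigo(M^{-1/2})$. Hence the column operator $(B'_n)_n$ is close in norm to $(B_n)_n$. Its kernel $\Ga(e^d)Z$ has the same dimension as $Z$ in each sector. So for a fixed large $M$, its nonzero singular values are bounded below.

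Finally, $D_se^{-d}$ differs from the identity on finitely many orbitals, so $\Ga(D_se^{-d})$ is bounded with a bounded inverse. Conjugation by this operator turns the $v'_n$ into bounded multiples of the $v_n^s$.
\end{proof}

Let $x=\sqrt\rho\,e^{i\theta}$ with $\rho\geqslant1$. A {\em wave packet} at $x$ is a vector of $\Hilb$ with coefficients $e^{-ik\theta}\rho^{-1/4}F((k-\rho)/\sqrt\rho)$, where $F$ stays in a bounded set of the Schwartz space. By Stirling's formula, $f_x$ is a wave packet. By Poisson summation, wave packets at $x$ and $y$ have scalar product $\bigo(\langle x-y\rangle^{-\infty})$. So a wave packet decays rapidly away from its center. For $t=\bigo(\rho)$, $\Sigma^t$ maps wave packets at $x$ to wave packets at $x_t=\sqrt{\rho+t}\,e^{i\theta}$. Expanding in coherent states, we deduce that the substitution $c_k\mapsto c_{k+t}$, which we call {\em shift by $t$}, maps operators of $\B$ local at $x$ to operators local at $x_t$.

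\begin{lemma}\label{lem:U}
There are unitaries $U_s$, mapping $Z$ onto $\Ga(D_s)Z$, which are generated by a Hamiltonian $\int_{|x|\geqslant1}K_x(s)\,dx$ with the following properties.
\begin{enumerate}
\item $K_x(s)\in\B$ is local at $x$ with size $|x|^{-2}$, and is covariant under rotations.
\item The shift of $K_x(s+1)$ by $1$ is $K_{x_1}(s)+\bigo(|x|^{-\infty})$.
\item The restriction of $\int_{|x|\geqslant r}K_x(s)\,dx$ to $U_sZ$ has norm $\bigo(1/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g$ have coefficients $e^{-ik\theta}\bigl((\rho+s)^{k+s}e^{-\rho-s}/(k+s)!\bigr)^{1/2}$. Let $g'$ be obtained by multiplying them by $(k-\rho)/\sqrt\rho$. Put $B_{x,s}=c(g)c(g')$ and $H'_s=\int_{|x|\geqslant1}B_{x,s}^*B_{x,s}\,dx$. Integrating over $\theta$, we see that $H'_s$ is $H_s$ with its $n$-th term multiplied by a constant times
$$\int_1^\infty(\rho+s)^{n+2s}e^{-2(\rho+s)}\frac{d\rho}{\rho}\ \sum_{k+l=n}\frac{(k-l)^2}{(k+s)!\,(l+s)!}.$$
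The two factors are comparable to $2^{-n}(n+2s-1)!$ and $n2^n/(n+2s)!$. So $H'_s$ is comparable to $H_s$, and is gapped. By Stirling's formula, $g$ and $g'$ are wave packets. The logarithmic $s$-derivative of the $k$-th coefficient of $g$ is
$$\tfrac12\bigl(\xi-\ln(1+\xi)\bigr)+\bigo(1/k),\qquad\xi=(k-\rho)/(\rho+s),$$
and this expansion may be differentiated in $k$. Hence $\rho\,\partial_sg$ and $\rho\,\partial_sg'$ are wave packets as well.

We set $K_x(s)=\mathcal I(\partial_s(B_{x,s}^*B_{x,s}))$, with the dynamics of $H'_s$ and one function $w$ for all $s$. This gives the first assertion. The shift of $B_{x,s+1}$ is $B_{x_1,s}$, up to a phase and $\bigo(|x|^{-\infty})$. So the second assertion follows from (LR). By (\ref{eq:filter}), the operator in the third assertion is
$$-i(H'_s)^{-1}\int_{|x|\geqslant r}B_{x,s}^*\,\partial_sB_{x,s}\,dx .$$
By the gap, its squared norm is at most $C\int_{|x|\geqslant r}\|\partial_sB_{x,s}\|^2dx=\bigo(r^{-2})$.
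\end{proof}

For $q=0,1,2,3$, the isometry $V_q=\Ga(\Sigma^q)U_q$ maps $Z$ onto $\Ga(z^q)Z$.

\begin{lemma}\label{lem:u0}
There is a unitary $u_0\in\B$, local at $0$ and preserving particle number and angular momentum, which maps $\Ga(z)Z\oplus c_0^*\Ga(z^3)Z$ onto $Z$.
\end{lemma}

\begin{proof}
For $\mu\in[0,1]$, define $H^\mu$ by multiplying the coefficient of $e_0\wedge e_n$ in $v_n$ by $\mu$, for all $n\geqslant3$. This coefficient is exponentially small in $n$, so $\partial_\mu H^\mu$ is local at $0$. For $\mu>0$, the new pair annihilators are proportional to the conjugates of the $B_n$ by $\mu^{n_0}$, where $n_k=c_k^*c_k$. So the gap is uniform for $\mu$ bounded below.

We have $H^0=n_0(n_1+n_2)+H''$, where $H''$ is comparable to the shift of $H_1$ by $1$. On $\{n_0=0\}$, it is gapped with kernel $\Ga(z)Z$. On $\{n_0=1\}$, the terms of the $B_n$ which contain $c_1$ or $c_2$ are controlled by $n_1+n_2$. So $H^0$ is comparable there to the sum of $n_1+n_2$ and the shift of $H_3$ by $3$. Hence it is gapped, with kernel $c_0^*\Ga(z^3)Z$.

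Restricting a symmetric polynomial to $z_1=0$ is onto, and its kernel consists of the multiples of $\prod z_i$. So $\ker H^0$ has the same dimension as $Z$ in each sector. The gap therefore persists for small $\mu$, and quasi-adiabatic continuation gives $u_0$.
\end{proof}

We now define two isometries of the Fock space of $\Hilb$,
$$V=u_0V_1,\qquad W=u_0\,c_0^*\,V_3 .$$
They have orthogonal ranges, and $Z=VZ\oplus WZ$. Moreover $V$ maps $Z_{N,m}$ to $Z_{N,m+N}$, and $W$ maps it to $Z_{N+1,m}$. So the vacuum $\mathbf 1$ and the vectors $M\mathbf 1$, where $M$ is a word in $V$ and $W$ ending with $W$, form an orthonormal basis of $Z$. We think of each word as followed by infinitely many $V$. The degree $m$ counts the pairs formed by a $V$ and a later $W$. Hence
\begin{equation}\label{eq:lowdeg}
\Psi_N\in\C\,W^N\mathbf 1,\qquad Z_{N,m}\subset W^{N-m}Z .
\end{equation}
We give $V$, $W$, $V_q$ the {\em lengths} $1$, $3$, $q$. The {\em position} of a letter is the total length of the letters on its left. Writing $0$ for $V$ and $100$ for $W$, the words become the root patterns of \cite{BH}.

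\subsection{Radial propagation}

\begin{prop}\label{prop:cone}
Fix $\ep>0$. Let $M$ be a product of operators $V$, $W$, $V_q$, of total length $t$. Let $\rho_1,\rho_2$ be integers with $t\leqslant(1-\ep)\rho_1$ and $\rho_2-\rho_1>2\rho_2^{3/4}$. Then, in operator norm,
$$M=\Theta_1\Theta_2\,(M_-\otimes M_0\otimes M_+)+\bigo(\rho_1^{-\infty}).$$
Here $\Theta_i$ is a neutral unitary of $\B(|k-\rho_i|<\rho_i^{3/4})$. The isometries $M_-$, $M_0$, $M_+$ map the Fock spaces of the orbitals in $[0,\rho_1-t)$, $[\rho_1-t,\rho_2-t)$, $[\rho_2-t,\infty)$ to those of $[0,\rho_1)$, $[\rho_1,\rho_2)$, $[\rho_2,\infty)$. The factor $M_0$ is unitary and depends on $M$ only through $t$.
\end{prop}

\begin{proof}
Move all shifts and creation operators to the right. Then $M$ consists of $\Ga(\Sigma^t)$, the filling of some of the first $t$ orbitals, and an evolution of duration $t$. The terms of this evolution are the $K_x(s)$ shifted by some $t'\leqslant t$. It is interrupted by at most $t$ shifted copies of $u_0$.

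Consider the cut $\rho_i$. The copies of $u_0$, and the terms with $||x|^2+t'-\rho_i|>\ep\rho_i/2$, involve only orbitals on one side of $\rho_i$ and at distance at least $\ep\rho_i/4$ from it, up to errors of sum $\bigo(\rho_i^{-\infty})$. The other terms have $|x|^2\geqslant\ep\rho_i/2$. So after the shift they are still local, with size $\bigo(1/\rho_i)$. Since $t\leqslant\rho_i$, (LR) applies near the circle $|z|^2=\rho_i$ as for a bounded time.

Remove the terms centered within distance $\rho_i^{1/8}$ of this circle, for $i=1,2$, and truncate the other ones. The resulting evolution is a tensor product. By Duhamel's formula, the correction is generated by the evolved removed terms. By (LR), these stay within distance $\rho_i^{1/5}$ of the circle, which gives $\Theta_i$. By the second assertion of Lemma \ref{lem:U}, the generator of $M_0$ at each time does not depend on the word, up to $\bigo(\rho_1^{-\infty})$.
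\end{proof}

Let $O\in\B(k<\rho)$ be neutral of norm $1$, and let $d_j(\sigma)$ be the distance from $W^{*j}OW^j$ to $\B(k<\sigma)$. For $t=3i\leqslant\sigma$, the proposition gives
$$d_j(\sigma)\leqslant d_{j-i}\bigl(\sigma+t-(\sigma+t)^{3/4}\bigr)+\bigo(\sigma^{-\infty}).$$
We iterate down to $j=0$, nearly doubling $\sigma$ at each step but the last. The errors are summable, so
\begin{equation}\label{eq:tail}
d_j(\sigma)=\bigo(\sigma^{-\infty})\qquad\text{if}\quad\rho\leqslant\sigma+3j-C(\sigma+j)^{3/4},
\end{equation}
uniformly in $j$, $\rho$ and $O$.

For real $\chi\in\mathcal C_c^\infty(\R)$, set $N_\chi=\sum\chi(k/R^2)c_k^*c_k$. Let $\widehat N_\chi$ be the operator of $Z$ which multiplies a word by the sum of the $\chi(k/R^2)$ over the positions $k$ of its letters $W$.

\begin{prop}\label{prop:charge}
We have $\|(N_\chi-\widehat N_\chi)P\|=\bigo(1)$.
\end{prop}

\begin{proof}
Let $N_t$ and $\widehat N_t$ correspond to the function $\chi((k+t)/R^2)$. The average of $K_x(s)$ over the circle $|x|^2=\rho$ commutes with the particle number and the angular momentum. In its commutator with $N_t$, we may therefore subtract from $\chi((k+t)/R^2)$ its affine approximation at $k=\rho$. The remainder is $\bigo((k-\rho)^2R^{-4})$. On the first $r^2$ orbitals centered at $x$, it has norm $\bigo(r^4\rho R^{-4})$. As $K_x(s)$ has size $1/\rho$, the commutator is $\bigo(R^{-4})$. It is rapidly decreasing for $\rho\geqslant CR^2$. Integrating over $\rho$, we get $[U_q,N_t]=\bigo(R^{-2})$. The same bound holds for $[u_0,N_t]$, since $u_0$ is neutral and local at $0$. Thus
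$$N_tV=VN_{t+1}+\bigo(R^{-2}),\qquad N_tW=W\bigl(N_{t+3}+\chi(t/R^2)\bigr)+\bigo(R^{-2}).$$
The $\widehat N_t$ satisfy these relations exactly. Since $V$ and $W$ have orthogonal ranges, the numbers $\delta_t=\|(N_t-\widehat N_t)P\|$ satisfy $\delta_t\leqslant\max(\delta_{t+1},\delta_{t+3})+CR^{-2}$. They vanish for $t\geqslant CR^2$.
\end{proof}

\section{The thermodynamic limit}\label{sec:limit}

We first show that edge excitations of bounded degree are not seen at the origin. The proof makes rigorous their usual description by oscillators, cf. \cite{DRR}.

\begin{lemma}\label{lem:edge}
Let $O$ be neutral and involve finitely many orbitals. For fixed $m$, the compression of $O-\langle\Psi_N,O\Psi_N\rangle$ to $Z_{N,\leqslant m}$ tends to $0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Put $R^2=3N$ and $p_k=R^{-k}\dG(z^k)$. This operator maps $Z_{N,m}$ to $Z_{N,m+k}$, and the monomials in the $p_k$ applied to $\Psi_N$ span these spaces. The estimates below concern restrictions to $Z_{N,\leqslant m}$, with $m$ fixed. Only orbitals of index at most $R^2+m$ occur there, so polynomial symbols may be cut off radially at $|z|=2R$. By Lemma \ref{lem:slow}, $(1-P)p_k^*=\bigo(1/R)$. Hence $q_k=Pp_k^*$ satisfies
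$$[q_k,p_l]=P[p_k^*,p_l]+Pp_l(1-P)p_k^*=R^{-2}P\,\dG(T)+\op{o}(1).$$
Here $T$ is a Toeplitz operator whose symbol is a polynomial in $z/R$ and $\bar z/R$ with bounded coefficients. It changes the angular momentum by $l-k$.

If $k=l$, the $j$-th eigenvalue of $T$ is $k^2(j/R^2)^{k-1}+\bigo(R^{-2})$. Proposition \ref{prop:charge} and (\ref{eq:lowdeg}) give $[q_k,p_k]=k/3+\op{o}(1)$. If $l>k$, $T$ is a weighted shift with weights of bounded variation, so $\|[T^*,T]\|_1=\bigo(1)$. For a unit vector $\Phi\in Z_{N,m}$, Lemma \ref{lem:slow} then gives
$$\|\dG(T)\Phi\|^2=\|\dG(T^*)\Phi\|^2+\bigo(1)=\|P\,\dG(T^*)\Phi\|^2+\bigo(1).$$
The last norm is at most the norm of $\dG(T)$ in degree $m-(l-k)$. By induction on $m$, $\dG(T)$ is bounded. Taking adjoints for $l<k$, we obtain $[q_k,p_l]=\frac k3\delta_{kl}+\op{o}(1)$.

Since $q_k\Psi_N=0$, the Gram matrix of the monomials tends to an invertible diagonal matrix. Finally $[O,p_k^*]=\bigo(R^{-k})$, so $\langle p_k\Phi,O\Phi'\rangle=\langle\Phi,Oq_k\Phi'\rangle+\op{o}(1)$, and symmetrically. By induction on the degrees of two monomial vectors, $\langle\Phi,O\Phi'\rangle=\langle\Phi,\Phi'\rangle\langle\Psi_N,O\Psi_N\rangle+\op{o}(1)$.
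\end{proof}

\begin{prop}\label{prop:mix}
There is a gauge invariant state $\om$ of $\B$ with the following property. For $\ep>0$, neutral $O\in\B(k<\rho)$ and $3j\geqslant(1+\ep)\rho$,
$$\bigl\|P\bigl(W^{*j}OW^j-\om(O)\bigr)P\bigr\|=\bigo(\rho^{-\infty})\|O\|.$$
Moreover $\om(W^*OW)=\om(O)$.
\end{prop}

\begin{proof}
Fix $O$. By (\ref{eq:tail}), the sequence $O_j=W^{*j}OW^j$ is relatively compact in $\B$. Let $O_\infty$ be a limit point. Since $W$ preserves the degree, Lemma \ref{lem:edge} shows that $PO_\infty P$ is a scalar $\lambda_n$ on the zero modes with $n$ particles. Translating such a zero mode to infinity, we get $\lambda_n=\lambda_0$. Since $WZ\subset Z$, the norm $\|P(O_j-\lambda_0)P\|$ is nonincreasing, so it tends to $0$. We set $\om(O)=\lambda_0$. This defines an invariant state.

We now estimate the rate. Let $\sigma$ be a large integer and let $O\in\B(k<\sigma)$ be self-adjoint of norm $1$. By (\ref{eq:tail}), $O_{\lfloor\sigma/2\rfloor}$ is within $1/16$ of a fixed finite-dimensional algebra. The convergence is uniform on the bounded sets of this algebra, so $\|P(O_\sigma-\om(O))P\|\leqslant1/4$.

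By (\ref{eq:tail}) again, $O_\sigma$ is within $\bigo(\sigma^{-\infty})$ of $\B(k<\sigma/2)$. So $\widetilde{O_\sigma}-\om(O)$ is within $\bigo(\sigma^{-\infty})$ of $\B(k<\sigma)$, and it commutes with $P$. Apply to it the function $\max(-\frac14,\min(\cdot,\frac14))$, which is H\"older continuous on self-adjoint operators. This does not change its compression to $Z$. We obtain $O'\in\B(k<\sigma)$ with
$$\|O'\|\leqslant1/4,\qquad P(O_\sigma-\om(O))P=PO'P+\bigo(\sigma^{-\infty}).$$
Repeating this $\sigma$ times, we get $P(O_{\sigma^2}-\om(O))P=\bigo(\sigma^{-\infty})$. For $O$ as in the statement, take $\sigma\sim\rho^{1/3}$ and use (\ref{eq:tail}) for the first $j-\sigma^2$ steps.
\end{proof}

From now on, $\Psi$ is the cyclic vector of the representation defined by $\om$. Entropies refer to $\om$ unless another state is indicated.

\begin{proof}[Proof of Theorem \ref{theo:limit}]
The estimate follows from Proposition \ref{prop:mix} and (\ref{eq:lowdeg}). Let $O$ involve finitely many orbitals. If $O$ is neutral, $PO\Psi_N$ has bounded degree, so $P(O-\om(O))\Psi_N\to0$. If $O$ increases the particle number, $PO\Psi_N=0$ for large $N$, because its angular momentum is too small. By density, for every $O\in\B$ of one of these two kinds,
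\begin{equation}\label{eq:stab}
\widetilde O\Psi=\om(O)\Psi,\qquad\|(O-\om(O))\Psi\|\leqslant\|(1-P)OP\|.
\end{equation}
A state $\sigma\leqslant2\om$ vanishes on the $B_x^*B_x$, so it is invariant under the dynamics of $H$. Then $\sigma(O)=\sigma(\widetilde O)=\om(O)$ by (\ref{eq:stab}). Taking adjoints as well, we get $\sigma=\om$. So $\om$ is pure.

Rotation invariance is clear. The translations are generated by $p=\dG(z)$ and $p^*$. We have $p^*\Psi_N=0$, and $p\Psi_N\in W^{N-1}Z$ is orthogonal to $\Psi_N$ with norm $\sqrt N$. So for neutral $O$ involving finitely many orbitals, Proposition \ref{prop:mix} gives $\langle\Psi_N,[O,p]\Psi_N\rangle=\bigo(N^{-\infty})$. Hence $\om$ is translation invariant.
\end{proof}

By Schur's lemma, the one-particle density matrix of $\om$ is a multiple of $\Pi$. By Proposition \ref{prop:charge}, it is $\Pi/3$.

\begin{prop}\label{prop:ring}
For $0<r<r'$, we have $I\bigl(\Disc(0,rR):\Disc(0,r'R)^c\bigr)\to0$.
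\end{prop}

\begin{proof}
It is enough to consider the mutual information $I(\rho_1,\rho_2)$ between the orbitals $k<\rho_1$ and $k\geqslant\rho_2$, where $\rho_1$ and $\rho_2-\rho_1$ are of order $R^2$. Apply Proposition \ref{prop:cone} to a power of $W$ with length $t\sim\rho_1/2$. By the invariance of $\om$, data processing and (\ref{eq:AF}),
$$I(\rho_1,\rho_2)\leqslant I\bigl(\rho_1-t+2\rho_1^{3/4},\ \rho_2-t-2\rho_2^{3/4}\bigr)+\bigo(\rho_1^{-\infty}).$$
After $\bigo(\ln R)$ steps, the first argument is below a fixed $\sigma$ and the second is still of order $R^2$. The errors add up to $\bigo(\sigma^{-\infty})$. A pure even state is clustering at infinity, and $\B(k<\sigma)$ is finite dimensional. So $I(\sigma,\rho)\to0$ as $\rho\to\infty$. We let $R$, and then $\sigma$, tend to infinity.
\end{proof}

\section{Hamiltonian flows and variation of the entropy}\label{sec:flows}

\subsection{Transport of the state}

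In the coordinates $\rho=|z|^2$ and $\theta$, a real function $h$ has the Hamiltonian vector field $X_h=h_\rho\partial_\theta-h_\theta\partial_\rho$. Its Kostant--Souriau operator is $\hat h=-i\nabla_{X_h}+h$, where $\nabla=d-i\rho\,d\theta$. The unitary $e^{-it\hat h}$ maps $L^2(A)$ onto $L^2(\phi_tA)$, where $\phi_t$ is the flow of $X_h$. Let $\alpha_t$ be the corresponding automorphism of $\A(\C)$, and let $\om^t=\om\circ\alpha_t^{-1}$ be the transported state. Then $S(\phi_tA)_{\om^t}=S(A)$.

We call {\em Killing functions} the linear combinations of $1$, $\op{Re}z$, $\op{Im}z$ and $|z|^2$. They generate the rigid motions. Their operators commute with $\Pi$ and preserve $\mathcal V$. The {\em strain} of $h$ is $|\partial_z^2h|$, which vanishes for Killing functions.

\begin{prop}\label{prop:K}
Let $h$ be $\mathcal C^{1,1}$ with compact support. Then $\om^t$ is the evolution of $\om$ under the Hamiltonian $\alpha_t(K(h))$, where $K(h)=\int K_x(h)\,dx$. The terms $K_x(h)$ are linear in $h$ and covariant under rigid motions. They are defined for all $h$ of polynomial growth. For every $p$, $K_x(h)$ is local at $x$ with size $\sup_y\langle x-y\rangle^{-p}|\partial_z^2h(y)|$.

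If $h=\chi(z/R)$ with $\chi\in\mathcal C_c^\infty$, then $\|\om^t-\om\|=\bigo(|t|/R)$.
\end{prop}

\begin{proof}
Put $T=\Pi\hat h\Pi$ and $T'=(1-\Pi)\hat h\Pi$. Since the modes orthogonal to $\Hilb$ are empty, $\dG(\hat h)$ may be replaced by $\dG(T+T'+T'^*)$ in $\om([\dG(\hat h),\cdot\,])$. By (\ref{eq:filter}) and (\ref{eq:stab}), $\dG(T)$ may then be replaced by $\mathcal I(J)$, where $J=i[H,\dG(T)]$. Since $J$ is a two-body operator, it equals $(2\pi)^{-1}\int c^*(f_x)[c(f_x),J]\,dx$. We take for $K_x(h)$ the self-adjoint part of
$$\frac1{2\pi}\,\mathcal I\bigl(c^*(f_x)[c(f_x),J]\bigr)+\frac2\pi\,c^*(T'f_x)\,c(f_x).$$
Then $\frac d{dt}\om^t(O)=i\om^t([\alpha_t(K(h)),O])$, as required.

By the Gaussian decay of the kernels, $K_x(h)$ is local at $x$, and its size is the $\mathcal C^1$ norm of $h$ with any weight $\langle x-\cdot\rangle^{-p}$. For a Killing function, $J$ and $T'$ vanish. So we may subtract a Killing function from $h$. The strain is the size of the symmetric gradient of $X_h$, and Korn's inequality in $L^3$ gives the stated bound.

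Let now $h=\chi(z/R)$. By integration by parts, $T$ is a Toeplitz operator with symbol $h+\op{const}\,\partial_z\partial_{\bar z}h$. The Hilbert--Schmidt norm of $T'$ is $\bigo(1/R)$, because $\|T'f_x\|\leqslant CR^{-2}\langle x/R\rangle^{-2}$. By Lemma \ref{lem:slow} and (\ref{eq:stab}), $K(h)$ has variance $\bigo(R^{-2})$, which gives the last assertion.
\end{proof}

Let $\phi$ be the time one map of a smooth, compactly supported, time-dependent Hamiltonian $h$. Its rescaling $R\phi(\cdot/R)$ is generated by $R^2h(\cdot/R)$, whose strain is bounded and whose flow is uniformly bi-Lipschitz. So $\alpha_t(K)$ is a local Hamiltonian, and (LR) gives the following.
\begin{itemize}
\item[(T)] Let $Y$ have diameter $\bigo(R)$ and let $\ep>0$. Up to a negligible error, the transported state on $Y$ is the image by a channel of the state $\om$ on $Y^{\ep R}$. The channel acts separately on parts at distance more than $2\ep R$. It acts trivially, and no neighborhood is needed, at distance more than $2\ep R$ from the support of the flow.
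\end{itemize}

\begin{cor}\label{cor:add}
Let $\Omega$ be a regular domain and let $D_1,\dots,D_b$ be the polygons bounded by the components of $\partial\Omega$. Then $S(R\Omega)=\sum S(RD_i)+\op{o}(1)$. This remains true if the curves $R\,\partial D_i$ are modified within a bounded distance.
\end{cor}

\begin{proof}
Let $D_1$ be innermost, and let $D'$ be a slightly larger polygon which meets no other component. By Moser's argument \cite{Mo}, a Hamiltonian diffeomorphism maps a smooth curve lying between $\partial D_1$ and $\partial D'$ onto a circle. By (T), (\ref{eq:AF}) and Proposition \ref{prop:ring}, $I(RD_1:(RD')^c)\to0$. Now $D_1$ is a component of $\Omega$ or of $\Omega^c$, and $S(A)=S(A^c)$ because $\om$ is pure. So erasing the curve $\partial D_1$ lowers the entropy by $S(RD_1)+\op{o}(1)$. We conclude by induction.
\end{proof}

\subsection{First variation}

Let $A$ be a bounded set. Fix a disc $\Disc$ and a neutral unitary $u$ which involves finitely many modes of $L^2(\Disc)$. We work in the state $u\Psi$, and the constants may depend on $u$ but not on $A$. The bound on $\rate_A$ in the next lemma is the one of \cite{VMV}. We also need the remainder.

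\begin{lemma}\label{lem:rate}
Let $K\in\A(E)$ be neutral and self-adjoint, with $\dim E\leqslant d$ and $\|K\|\leqslant1$. Let $g_K(s)$ be the entropy of $A$ in the state $ue^{isK}\Psi$. Then for $|s|\leqslant1/2$,
$$g_K(s)=g_K(0)+s\,\rate_A(K)+\bigo\bigl(s^2(d+|\ln|s||)\bigr),$$
where $\rate_A(K)$ is linear in $K$ and is $\bigo(d)$.
\end{lemma}

\begin{proof}
Replacing $K$ by $uKu^*$, we let it act on $\psi=u\Psi$. We enlarge $E$ so that it is stable under multiplication by $1_A$. The reduced state on the other modes of $A$ does not depend on $s$, so $g_K$ has oscillation $\bigo(d)$.

For two such operators $K$ and $K'$, consider the equal mixture of $e^{2isK}\psi$ and $e^{2isK'}\psi$. Its total entropy is $\bigo(s^2|\ln|s||)$. This bounds the difference between its entropy on $A$ and the mean of the two entropies. The mixture is also at distance $\bigo(s^2)$ from $e^{is(K+K')}\psi$. By the Alicki--Fannes inequality,
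$$g_K(2s)+g_{K'}(2s)-2g_{K+K'}(s)=\bigo\bigl(s^2(d+|\ln|s||)\bigr).$$
With $K'=0$ and any point of the orbit in place of $\psi$, this bounds the second differences of $g_K$. So $g_K$ is $\mathcal C^1$. Summing over dyadic values of $s$ gives the expansion and the bound on $\rate_A$. For general $K'$, the same inequality gives additivity.
\end{proof}

By summing over successive approximations, $\rate_A$ extends continuously to the local operators of $\B$, and to the $\dG(T)$ with $T$ of trace class. It vanishes on operators supported in a disc which is far enough from $\partial A$. So Proposition \ref{prop:K} implies that
\begin{equation}\label{eq:bound}
\int|\rate_A(K_x(h))|\,dx\leqslant C_p\sum_Q\langle\op{dist}(Q,\partial A)\rangle^{-p}\sup_Q|\partial_z^2h|,
\end{equation}
where $Q$ runs over the unit squares.

\begin{prop}\label{prop:var}
Let $h$ be $\mathcal C^{1,1}$ with compact support, and constant on $\Disc$ if $u\neq1$. Let $A_t$ be uniformly bounded sets, such that $A_t$ and $\phi_tA$ differ by a set of measure $\bigo(t^2)$. Then
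$$\frac d{dt}\Big|_{t=0}S(A_t)_{u\Psi}=\int\rate_A(K_x(h))\,dx.$$
\end{prop}

\begin{proof}
We only use $u\neq1$ when $A_t\cap\Disc$ is fixed, and we assume this. By (\ref{eq:small}), we may take $A_t=\phi_tA$. Its entropy is that of $A$ in the state transported to time $-t$. By Proposition \ref{prop:K}, this state is at distance $\bigo(t^2)$ from $ue^{itK(h)}\Psi$. The operator $K(h)$ can be approximated within $\bigo(n^{-\infty})$ by operators involving $n$ modes. Take $n\sim|t|^{-1/10}$ and apply (\ref{eq:AF}) and Lemma \ref{lem:rate}.
\end{proof}

\subsection{Bendings}\label{sec:bend}

A {\em bending} is a smooth family of polygons $D_t$ along which the area and the length of each side are constant. Corners of angle $\pi$ are allowed. Let $\zeta_t(s)$ be the positive arc length parametrization of $\partial D_t$, and let $\vartheta_t(s)$ be the angle of its tangent. The measure $\mu=d(\partial_t\vartheta_t)$ has a smooth density on the sides, and the atom $-\dot\theta_i$ at a corner of angle $\theta_i$.

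Since $|x-y|^2$ generates the rotations around $y$, the velocity of $\zeta(s)$ is $X_{\kappa_s}(\zeta(s))$, where the $\kappa_s$ are Killing functions with $d\kappa_s=|x-\zeta(s)|^2d\mu(s)$. The curve stays closed when the total increment of $\kappa_s$ is a constant function. This constant is the flux of the velocity through the curve, up to a factor. So the condition for a bending is
\begin{equation}\label{eq:closure}
\oint|x-\zeta(s)|^2\,d\mu(s)=0\qquad\forall\,x.
\end{equation}
In particular $\oint d\mu=0$. If four points $y_j$ are not on a circle or a line, the $|x-y_j|^2$ form a basis of the Killing functions. So any defect in (\ref{eq:closure}) can be cancelled by adding atoms at four such points of the curve, or smooth bumps near them. Their masses are bounded by a constant times the defect. We call this {\em compensation}. Integrating in $t$ then produces a bending.

Suppose that $\mu$ consists of atoms, the {\em hinges}. Then each side moves rigidly, with a Killing function $\kappa_i$. The motion is generated by $h=\sum\chi_i\kappa_i$, where the cutoffs $\chi_i$ sum to $1$ near the curve and are homogeneous of degree $0$ near each hinge, and $\chi_i=1$ around the $i$-th side. The strain is $\bigo(\|\mu\|)$. On its support, the distance to the curve is comparable to the distance to the hinges. By (\ref{eq:bound}), the entropy of $RD_t$ varies at a rate $\bigo(\|\mu\|)$, uniformly in $R$.

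\subsection{Locality of the conditional entropy}

\begin{prop}\label{prop:local}
Let $D_R$ be polygons with $0$ on their boundary, which converge side by side in $\mathcal C^1$ to a polygon $D$. We count $0$ as a corner, possibly of angle $\pi$, and denote by $\Cone$ the tangent sector of $D$ at $0$. Let $\Disc$ be centered at $0$, and let $X_R\subset\Disc$ converge in measure to $X$. Then, in the state $u\Psi$,
$$S(X_R\,|\,RD_R\setminus\Disc)\longrightarrow S(X\,|\,\Cone\setminus\Disc).$$
This remains true if $RD_R$ is modified within a bounded distance of its other corners.
\end{prop}

\begin{proof}
On a fixed disc, the one-particle density matrix of $u\Psi$ has rapidly decreasing eigenvalues. So subsets of vanishing measure have vanishing entropy, and we may take $X_R=X$. Since $RD_R$ converges locally to $\Cone$, monotonicity gives the upper bound.

For the lower bound, fix a point on each side of $\Cone$, at a large distance $n$ from $\Disc$. Let $\Cone_\eta\supset\Cone$ be obtained by turning the two sides outward around these points, through a small angle $\eta$. We claim that
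\begin{equation}\label{eq:outer}
S(X\,|\,\Cone_\eta\setminus\Disc)\geqslant S(X\,|\,\Cone\setminus\Disc)-C\eta .
\end{equation}
Choose a polygon $D'\subset\Cone$ equal to $\Cone$ near $0$. Bend $RD'$ with hinges at the two points and compensation at four distant points, keeping the part near $\Disc$ fixed. We get sets $A_{R,\eta}$, which agree with $\Cone_\eta$ in a disc of radius $R/C$. The generating function can be taken to vanish on $\Disc$. Its strain is bounded. Outside a disc of radius $\bigo(n)$, its support is as described in Section \ref{sec:bend}. By (\ref{eq:bound}) and Proposition \ref{prop:var}, the entropies of $A_{R,\eta}\setminus\Disc$ and of its union with $X$ are Lipschitz in $\eta$, uniformly in $R$. Hence
$$S(X\,|\,A_{R,\eta}\setminus\Disc)\geqslant S(X\,|\,RD'\setminus\Disc)-C\eta\geqslant S(X\,|\,\Cone\setminus\Disc)-C\eta.$$
Every bounded part of $\Cone_\eta$ lies in some $A_{R,\eta}$, so (\ref{eq:outer}) follows.

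Let $\Cone'$ be the open sector obtained by widening $\Cone$ by $\eta/2$ on each side. It is contained in $\Cone_\eta$ outside a bounded set. In a small disc around $0$, it contains $\overline D\setminus\{0\}$. The rest of $D$ is a topological disc attached along an arc, and $\Cone'$ has infinite area. So by Moser's argument, there is a Hamiltonian isotopy which fixes a neighborhood of $0$ and whose time one map sends $\overline D\setminus\{0\}$ into $\Cone'$.

Transport $u\Psi$ by the rescaled isotopy. This affects neither $u$ nor $X$. For small $\ep$ and large $R$, the conditioning set which (T) requires is contained in $\Cone_\eta\setminus\Disc$, up to a bounded set of vanishing measure. By data processing and (\ref{eq:AF}),
$$S(X\,|\,RD_R\setminus\Disc)\geqslant S(X\,|\,\Cone_\eta\setminus\Disc)-\op{o}(1).$$
We conclude with (\ref{eq:outer}), letting $\eta\to0$.
\end{proof}

We use two consequences for the state $\om$. First, a fixed modification of $RD_R$ inside $\Disc$ changes its entropy by a quantity which converges. The limit depends only on $\Cone$ and on the modification. Second, if $K$ is local at $0$ and of one of the kinds above, then $\rate_{RD_R}(K)$ has a limit which depends only on $K$ and $\Cone$. Indeed, the difference quotients in Lemma \ref{lem:rate} converge, by the proposition with $u=e^{isK}$ and $u=1$, and the remainder is uniform.

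\section{Asymptotics of $S(RD)$}\label{sec:asymp}

In this section, the remainders $\op{o}(1)$ are uniform when the domains vary in a compact smooth family. This comes from the fact that Proposition \ref{prop:local} allows the polygon to depend on $R$.

\begin{prop}\label{prop:bend}
There is a $\mathcal C^1$ function $a$ on $(0,2\pi)$, with $a(\pi)=0$, such that
$$F_R(D):=S(RD)+\sum_ia(\theta_i)$$
is constant up to $\op{o}(1)$ along every bending.
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:bend} for the boundary of $A=RD_t$. A short arc of this curve is a Lipschitz graph. So we can choose smooth cutoffs $\chi_s$, homogeneous of degree $0$ around $\zeta(s)$ and uniformly bounded with their derivatives, as follows. The function $\chi_s$ is $1$ on a cone around the part of the arc which follows $\zeta(s)$, and $0$ on a cone around the part which precedes it. Put $h_s=\chi_s|x-\zeta(s)|^2$. Near the middle of a short arc $[s_0,s_1]$, define
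$$h=\kappa_{s_0}+\int_{s_0}^{s_1}h_s\,d\mu(s).$$
These definitions agree within a distance $R/C$ of the curve, and we cut $h$ off further away. The function $h$ is $\mathcal C^{1,1}$, and its gradient at $\zeta(s)$ is that of $\kappa_s$. So it generates the motion of the curve. By Proposition \ref{prop:var}, linearity and (\ref{eq:bound}),
$$\frac d{dt}S(RD_t)=\oint\nu_R(s)\,d\mu(s)+\bigo(R^{-\infty}),\qquad\nu_R(s)=\int\rate_A(K_x(h_s))\,dx,$$
where the last integral is over a disc of radius $R/C$ around $\zeta(s)$.

In this disc, the curve and the support of the strain of $h_s$ lie in disjoint cones. So the integrand is $\bigo(\langle x-\zeta(s)\rangle^{-\infty})$, uniformly. By the second consequence of Proposition \ref{prop:local}, $\nu_R(s)$ converges. The limit does not depend on the cutoff: the difference of two choices, truncated at distance $R/C$, generates a flow which preserves $A$. By Euclidean invariance, the limit is a function $\nu(\theta)$ of the angle at $\zeta(s)$. It is continuous, since the angle may depend on $R$ in Proposition \ref{prop:local}.

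Using dominated convergence and $\oint d\mu=0$, we find that the derivative tends boundedly to $-\sum(\nu(\theta_i)-\nu(\pi))\dot\theta_i$. We define $a$ by $a'=\nu-\nu(\pi)$ and $a(\pi)=0$.
\end{proof}

We now change the topology. Let four half-lines cut the plane into consecutive sectors $\Cone_1,\dots,\Cone_4$, of angles $\beta_1,\dots,\beta_4$, with $\beta_3<\pi$. Let $\Lambda$ be an open set with tangent cone $\Cone_1\cup\Cone_3$ at $0$, of one of two types:
\begin{enumerate}
\item[(I)] the union of two polygons whose closures meet only at $0$;
\item[(II)] a polygon from which a smaller one is removed. The two boundaries meet only at $0$, and the smaller polygon has tangent sector $\Cone_2$.
\end{enumerate}
We assume that none of these polygons is a round disc. For $\ell\geqslant1$, put
$$Y=R\Lambda\setminus\Disc(0,\ell),\qquad X=\Disc(0,\ell)\setminus\Cone_2 .$$
If the sides are curved near $0$, $\Cone_2$ stands here for the corresponding curved sector of $(R\Lambda)^c$. Near $0$, the boundary of $Y$ consists of the truncated corners of $\Cone_1$ and $\Cone_3$. The boundary of $XY$ consists of the corner of $\Cone_2$ and the truncated corner of $\Cone_4$.

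\begin{lemma}\label{lem:neck}
Let $A$ be $Y$ or $XY$. By pulling the corresponding two corners of $\Lambda$ a small distance $\delta$ apart, one obtains regular domains $\Lambda_\delta$. They have the same area and side lengths as $\Lambda$, their new angles are $\pi+\bigo(\delta)$, and
$$S(A)=S(R\Lambda_\delta)+k_A(\ell)+\bigo(1/\ell)+\bigo(\delta)+\op{o}(1).$$
The two constants $k_A(\ell)$, and the bound in $\bigo(1/\ell)$, depend only on the four sectors. In particular, they are the same for both types.
\end{lemma}

\begin{proof}
One of the two sectors concerned has angle less than $\pi$. Translate its corner into this sector, along the bisector, at unit speed and for a time $t\in[0,\delta R]$. Keep the other corner fixed. The translation is generated by a linear function $\kappa$ which vanishes on the bisector.

If the two corners lie on different boundary components, translate the whole component. Otherwise they are joined by two arcs. On each arc, we use four hinges far from $0$ to pass from the Killing function $0$ to $\kappa$. Their angular velocities are $\bigo(1/R)$. This defines $\Lambda_\delta$, independently of $R$ and $\ell$.

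Near $0$, the sum of the distances from a point $x$ to the two parts of the boundary is at least $(\ell+t+|x|)/C$. So there we can take $h=\chi\kappa$, where the cutoff $\chi$ varies on this scale, and only at such a distance from the boundary. The strain is bounded, and its contribution to (\ref{eq:bound}) is $\bigo((\ell+t)^{-2})$. The hinges contribute $\bigo(1/R)$. The total variation of the entropy is thus $\bigo(1/\ell)+\bigo(\delta)+\op{o}(1)$.

At the end, the set is $R\Lambda_\delta$ with one or two truncated corners. By Corollary \ref{cor:add} and Proposition \ref{prop:local}, each truncation changes the entropy by a constant plus $\op{o}(1)$. For both types, the polygons to which the proposition is applied have the same tangent sectors. These are $\Cone_1$ and $\Cone_3$ for $A=Y$, and the complement of $\Cone_4$ for $A=XY$.
\end{proof}

\begin{theo}\label{theo:shape}
There are real numbers $\alpha$ and $\gamma$ such that, for every polygon $D$,
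$$F_R(D)=\alpha R\,|\partial D|-\gamma+\op{o}(1).$$
The remainder is uniform on compact smooth families which contain no round disc.
\end{theo}

\begin{proof}
Write $m(D)\in\R^2$ for the perimeter and the area of $D$.

1. Every polygon can be bent into a smooth one. Indeed, let $\vartheta^\ep$ be a smoothing of the tangent angle $\vartheta$ within distance $\ep$ of the corners. The measure $d(\vartheta^\ep-\vartheta)$ has bounded variation, and zero mass near each corner. So its defect in (\ref{eq:closure}) is $\bigo(\ep)$. We compensate with smooth bumps and integrate up to time $1$. For small $\ep$ the curve stays embedded, because it remains a graph near each corner. Locally, this construction depends smoothly on parameters.

2. Fix four sectors, $\Cone_1$ being a half-plane. Let $T_v\subset\Cone_3$ be triangles with tangent sector $\Cone_3$ at $0$, parametrized by small $v\in\R^2$ so that $m(T_v)=m(T_0)+v$. Let $D$ be smooth and not a disc. By a rigid motion, place it inside $\Cone_1$, so that it touches $\partial\Cone_1$ only at $0$ and has positive curvature there. Apply Lemma \ref{lem:neck} to $\Lambda=D\cup T_v$.

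The set $Y$ is contained in $(\Cone_1\cup\Cone_3)\setminus\Disc(0,\ell)$ and converges locally to it. By monotonicity, $S(X|Y)$ has a limit, which depends only on $\ell$. For $A=Y$, Corollary \ref{cor:add} gives $S(R\Lambda_\delta)=S(RD)+S(RT_v)+\op{o}(1)$. For $A=XY$, the $\Lambda_\delta$ with $\delta>0$ form a bending. We continue it to a smooth polygon $J(D,v)$ by step 1.

Letting $R\to\infty$ and then $\delta\to0$, we see that the limit points of $F_R(J(D,v))-F_R(D)-F_R(T_v)$ are within $\bigo(1/\ell)$ of a number depending only on $\ell$. As $\ell$ is arbitrary, there is a constant $\gamma$ such that
\begin{equation}\label{eq:sum}
F_R(J(D,v))=F_R(D)+F_R(T_v)+\gamma+\op{o}(1).
\end{equation}
Moreover $m(J(D,v))=m(D)+m(T_v)$.

3. Let $D_y$ be a smooth family of such domains, with $y$ close to $0$. We may choose $J(D_y,v)$ to depend smoothly on $(y,v)$. A family of smooth polygons with constant $m$ is a bending. So by (\ref{eq:sum}), $F_R(D_y)+F_R(T_v)$ depends only on $m(D_y)+v$, up to $\op{o}(1)$. With $g_R(v)=F_R(T_v)-F_R(T_0)$ and $v'=m(D_y)-m(D_0)$, this reads
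\begin{equation}\label{eq:cauchy}
F_R(D_y)-F_R(D_0)=g_R(v+v')-g_R(v)+\op{o}(1).
\end{equation}
For a family of ellipses, $v'$ takes all small values. Comparing with $v=0$, we get $g_R(v+v')=g_R(v)+g_R(v')+\op{o}(1)$ near the origin.

It follows that $g_R=L_R+\op{o}(1)$ near the origin, for a linear form $L_R$. This is Hyers' stability argument \cite{Hy}. On a segment $[0,\eta]$ of an axis, subtract the linear function which agrees with $g_R$ at $\eta$. The difference $\tilde g$ is bounded and satisfies $2\tilde g(v)=\tilde g(2v\bmod\eta)+\op{o}(1)$, so $\sup|\tilde g|=\op{o}(1)$.

By (\ref{eq:cauchy}), $F_R-L_R\circ m$ is locally constant up to $\op{o}(1)$. Any two smooth Jordan domains which are not discs are joined by a smooth path of such domains. So $F_R=L_R\circ m+c_R+\op{o}(1)$ on all of them, and (\ref{eq:sum}) gives $c_R\to-\gamma$. By step 1, every polygon which is not a disc satisfies
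$$F_R(D)=\alpha_RR\,|\partial D|+\beta_RR^2|D|-\gamma+\op{o}(1).$$

4. We have $F_R(tD)=F_{tR}(D)$. Applying this to two polygons with independent $m$, we get $\alpha_{tR}-\alpha_R=\op{o}(R^{-1})$ and $\beta_{tR}-\beta_R=\op{o}(R^{-2})$, uniformly for $t\in[1,2]$. Summing over dyadic scales, $\alpha_R=\alpha+\op{o}(R^{-1})$ and $\beta_R=\beta+\op{o}(R^{-2})$.

Let $D$ be a centered ellipse. By Corollary \ref{cor:add}, the ring between $RD$ and $(1+\ep)RD$ has entropy $\beta(1+(1+\ep)^2)|D|R^2+\bigo(R)$. By subadditivity over unit squares, this is $\bigo(\ep R^2)$. So $\beta=0$.

5. It remains to treat a round disc $D$. Write it as the union of two overlapping circular segments $D'$ and $D''$, with parallel chords. Strong subadditivity gives $S(RD)\leqslant S(RD')+S(RD'')-S(R(D'\cap D''))$. The corner terms cancel, and we obtain the upper bound. Next let $D'$ be a small translate of $D$. Then $2S(RD)\geqslant S(R(D\cup D'))+S(R(D\cap D'))$. The four angles are as close to $\pi$ as we wish, and we obtain the lower bound.
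\end{proof}

Let us insert this result in Lemma \ref{lem:neck}, using Corollary \ref{cor:add}. The perimeters cancel in $S(X|Y)$. Passing from $Y$ to $XY$ removes one boundary component for type (I), and adds one for type (II). The corner of $\Cone_2$ counts with the angle $2\pi-\beta_2$ for type (I), and $\beta_2$ for type (II). So for two sets with the same sectors,
\begin{equation}\label{eq:neck}
S(X|Y_{\rm I})-S(X|Y_{\rm II})=2\gamma+a(\beta_2)-a(2\pi-\beta_2)+\bigo(1/\ell)+\op{o}(1).
\end{equation}

\section{The constant $\gamma$}\label{sec:gamma}

Let $\Ring=\{R/3<|z|<3R\}$. We cut it into four sets $A_1,A_2,A_3,A_4$, according to whether $|\theta|$ belongs to $[0,\frac12)$, $[\frac12,1)$, $[1,2)$ or $[2,\pi]$. Note that $A_2$ and $A_3$ have two components. We write $A_{12}$ for $A_1A_2$, and so on. By Theorem \ref{theo:shape} and Corollary \ref{cor:add}, the lengths and the corners cancel in the two combinations
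\begin{equation}\label{eq:cmi}
I(A_1:A_4|A_{23})\to2\gamma,\qquad I(A_2:A_4|A_3)\to0 .
\end{equation}

\subsection{The lower bound}

Let $\mathcal G$ be the isometry of $L^2(\C)$ given by $(\mathcal G\psi)(\rho,\theta)=e^{i\theta}\psi(\rho-1,\theta)$ for $\rho>1$. For $q=0,1,2$, let $\om_q$ be the state $\om$ transported by $\mathcal G^q$. The entropy of a set in $\om_q$ is the entropy in $\om$ of its image under $\rho\mapsto\rho-q$.

\begin{lemma}\label{lem:sectors}
Up to errors $\op{o}(1)$ in norm, the following holds.
\begin{enumerate}
\item On $\Ring$, $\om_q$ coincides with $\om(V_q^*\cdot V_q)$.
\item On $A_{123}$ and on $A_{234}$, $\om_q$ coincides with $\om$.
\item On $\Ring$, the states $\om_0$, $\om_1$, $\om_2$ are mutually orthogonal.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the orbitals $k\geqslant R^2/20$ matter on $\Ring$. The vectors $\mathcal G^qe_k$ and $e_{k+q}$ have the same angular momentum and nonnegative radial parts. By Stirling's formula, they differ by $\bigo(1/k)$. So they are related by a rotation through an angle $\bigo(1/k)$, towards a mode orthogonal to $\Hilb$. The second quantization of these rotations moves a unit vector of the Fock space of $\Hilb$ by at most $C(\sum k^{-2})^{1/2}=\bigo(1/R)$. Thus $\om_q$ coincides on $\Ring$ with the transport of $\om$ by $\Sigma^q$. Moreover, $U_q$ changes the expectation of $O\in\B(k\geqslant R^2/20)$ in a zero mode by $\bigo(1/R)\|O\|$. Indeed, the terms $K_x(s)$ with $|x|<R/10$ almost commute with $O$, and the third assertion of Lemma \ref{lem:U} controls the others. This proves the first assertion.

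On a sector of $\Ring$, $\mathcal G^q$ coincides with $e^{i\hat h}$, where $h$ is $q\theta$ multiplied by a cutoff of scale $R$. So the second assertion follows from the last part of Proposition \ref{prop:K}.

Let $\chi$ equal $1$ on $[0,1]$ and $0$ on $[4,\infty)$. The unitary $\exp(2\pi iN_\chi)$ belongs to $\B(R^2\leqslant k\leqslant4R^2)$. In the transport of $\om$ by $\Sigma^q$, $N_\chi$ has mean $\om(N_\chi)-q/3$. Its variance is $\bigo(R^{-2})$, by Lemma \ref{lem:slow} and (\ref{eq:stab}). So this unitary distinguishes the three states.
\end{proof}

Choose $q$ uniformly at random, and let $\bar\om$ be the mean of the $\om_q$. For any set $A$, $S(A)_{\bar\om}$ is the mean of the $S(A)_{\om_q}$ plus the mutual information $I(q:A)$. By Lemma \ref{lem:sectors} and the Alicki--Fannes inequality, $I(q:A)$ tends to $0$ for $A_{123}$, $A_{234}$ and $A_{23}$, and to $\ln3$ for $\Ring$. The first limit in (\ref{eq:cmi}) holds in each $\om_q$, since only the radii change. Hence
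\begin{equation}\label{eq:lower}
0\leqslant I(A_1:A_4|A_{23})_{\bar\om}\longrightarrow2\gamma-\ln3 .
\end{equation}

\subsection{States on an annulus}

We use the recovery theorem of \cite{FR}, in the form proved for separable Hilbert spaces in \cite{JRSWW}. It gives a channel from $A_3$ to $A_{34}$ which maps the state on $A_{23}$ to the state on $A_{234}$, up to an error $2I(A_2:A_4|A_3)^{1/2}$ in trace norm. This channel is an average of rotated Petz maps. It is built from the neutral density matrices of $A_3$ and $A_{34}$, so it is gauge covariant and acts only on these modes.

Apply it to the state $\om$ on $A_{123}$. We obtain a state $\tau$ on $\Ring$, which we extend by the vacuum. By (\ref{eq:cmi}),
\begin{equation}\label{eq:tau}
\tau=\om\ \text{ on }A_{12},\qquad\tau=\om+\op{o}(1)\ \text{ on }A_{234}.
\end{equation}

\begin{prop}\label{prop:class}
For every $\ep>0$ there is $\delta>0$ with the following property. For large $R$, there is $r\in[1,2]$ such that, on the ring $\{||z|-rR|<\delta R\}$, $\tau$ is within $\ep$ of a convex combination of $\om_0$, $\om_1$, $\om_2$.
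\end{prop}

\begin{proof}
1. We first replace $\tau$ by a state on $Z$. Let $\chi$ be a smooth cutoff of scale $R$, supported in $\Ring$ and equal to $1$ for $\frac12\leqslant|z|/R\leqslant\frac52$. Put $G=\Pi\chi\Pi+(1-\Pi)\chi(1-\Pi)$. Let $\tau'$ and $\om'$ be the compositions of $\tau$ and $\om$ with the map induced by $G$. They are density matrices on the Fock space. On $\{0.6<|z|/R<2.4\}$, $\tau'$ agrees with $\tau$ up to a negligible error.

Since $G$ commutes with $\Pi$, $\om'$ lives in the lowest Landau level. We have $\om'(B_x^*B_x)=\|c(Gf_x)c(Gf'_x)\Psi\|^2$. Expand $\chi$ at $x$. In $Gf_x\wedge Gf'_x$, the terms of order $0$ and $1$ belong to $\mathcal V$, and the rest is $\bigo(R^{-2})$. Integrating over $x$, we get $\om'(H)=\bigo(R^{-2})$.

Let $\mathcal U_1=\{\frac15<|z|/R<5,\ |\theta|<0.9\}$, and let $\mathcal U_2$ be the complement of $\{\frac14<|z|/R<4,\ |\theta|<0.6\}$. By (\ref{eq:tau}), $\tau'=\om'+\op{o}(1)$ on a neighborhood of width $R/C$ of each $\mathcal U_i$. Put $T_1=(1-\Pi)1_{\mathcal U_1}(1-\Pi)$ and $T_2=1-\Pi-T_1$. The operator $\Ga(1-T_i)$ is supported in the neighborhood of $\mathcal U_i$, up to a negligible error, and has expectation $1$ in $\om'$. Expanding tensor powers, we have
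$$1-\Ga(\Pi)\leqslant(1-\Ga(1-T_1))+(1-\Ga(1-T_2)).$$
So $\tau'(\Ga(\Pi))\to1$. Next let $H_{(1)}$, $H_{(2)}$, $H_{(12)}$ be the parts of $H$ centered in $\mathcal U_1$, $\mathcal U_2$ and $\mathcal U_1\cap\mathcal U_2$. The complements of the $\mathcal U_i$ are at distance at least $R/C$. So as in \cite{HHKL}, (LR) gives for fixed $t$
$$e^{itH}=e^{itH_{(1)}}e^{-itH_{(12)}}e^{itH_{(2)}}+\bigo(R^{-\infty}).$$
The expectation of each factor tends to $1$ in $\om'$, hence in $\tau'$. So $\tau'(e^{itH})\to1$. Integrating against $w$ and using the gap, we find that $\tau'$ is within $\op{o}(1)$ of a state $\tau''$ supported on $Z$.

2. The state $\tau''$ defines a probability on words. We show that it has few letters $V$ in the ring. Let $\chi\geqslant0$ now be supported in $(\frac12,5)$ and equal to $1$ on $[1,4]$. Write $g=\chi(|z|^2/R^2)$ as $g_1+g_2$, with smooth functions of scale $R$ supported in $A_{12}$ and $A_{234}$. The Hilbert--Schmidt norm of $(1-\Pi)g_i\Pi$ is bounded. So by Lemma \ref{lem:slow} and (\ref{eq:stab}), the commuting observables $\dG(g_i)$ have bounded variance in $\om$. By (\ref{eq:tau}), the law of $\dG(g)-\frac13R^2\int\chi$ is tight in $\tau$, hence in $\tau''$.

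The eigenvalues of $\Pi g\Pi$ differ from the $\chi(k/R^2)$ by a sequence with bounded $\ell^1$ norm. So Proposition \ref{prop:charge} gives $\|(\dG(g)-\widehat N_\chi)P\|=\bigo(1)$. By Duhamel's formula, the characteristic functions of these two observables differ by $\bigo(|t|)$. Thus $\widehat N_\chi-\frac13R^2\int\chi$ is tight as well. Since $W$ has length $3$, this quantity equals
$$-\tfrac13\sum\chi(k/R^2)+\bigo(1),$$
where $k$ runs over the positions of the letters $V$. So the number of letters $V$ with position in $[R^2,4R^2]$ is tight.

Given $\ep'>0$, cut this interval into windows of length about $4\delta'R^2$, whose ends are multiples of $3$. If $\delta'$ is small enough, one of them contains no letter $V$ with probability at least $1-\ep'$. Let $t_0$ be its left end.

3. Let $M$ run over the words whose length reaches or exceeds $t_0$ at their last letter and not before. Then $Z=\bigoplus MZ$, and $M$ has length $t_0+q$ with $q\in\{0,1,2\}$. With $j=\lfloor\delta'R^2\rfloor$, $\tau''$ is within $C\sqrt{\ep'}$ of a state supported on $Z'=\bigoplus MW^jZ$.

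Let $O\in\B(\delta'R^2\leqslant k-t_0\leqslant2\delta'R^2)$ be neutral of norm $1$. Apply Proposition \ref{prop:cone} with cuts near $t_0+\frac12\delta'R^2$ and $t_0+\frac52\delta'R^2$. For every product $M'$ of length $t\leqslant t_0+2$, we get $OM'=M'O_t+\bigo(R^{-\infty})$, where $O_t$ depends only on $t$. In particular, $O_tV=VO_{t+1}$ and $O_tW=WO_{t+3}$, up to negligible errors.

We apply these two relations letter by letter. At each stage, the error is block diagonal with respect to the prefixes, which have orthogonal ranges. So the total error is negligible, although there are many words. Hence $O$ acts on $\bigoplus MZ$ as $\bigoplus O_{t_0+q}$.

Since $O_{t_0+q}\in\B(k<\frac52\delta'R^2)$, Proposition \ref{prop:mix} shows that the compression of $O$ to $Z'$ is, up to a negligible error, the scalar $\om(O_{t_0+q})$ on each summand. To compute it, take $M'=V_qW^{t_0/3}$ and use the invariance of $\om$. We find $\om(V_q^*OV_q)+\op{o}(1)$, which is $\om_q(O)+\op{o}(1)$ by Lemma \ref{lem:sectors}. It remains to choose $\ep'$ small, and a ring lying inside the range of orbitals considered.
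\end{proof}

\subsection{The upper bound}

An error $\ep$ in norm gives no control on the entropy of the whole ring. This is why we use (\ref{eq:neck}), which involves only the conditional entropy of a fixed set $X$.

Fix four sectors and $\ell$. Take $\ep>0$, and let $\delta$ and $r$ be given by Proposition \ref{prop:class}. Choose a set $\Lambda_{\rm II}$ of type (II) which goes once around the ring $\{||z|-r|<\delta\}$. We place its neck at the point $r$, and let it coincide with a thinner round ring for $|\theta|>\frac14$. Let $\Lambda_{\rm I}$ be the union of $\Lambda_{\rm II}\cap\{|\theta|\leqslant1\}$ and $R^{-1}A_3$. It is of type (I), with the same neck. As $r$ varies, these sets can be chosen in compact smooth families.

The recovery channel acts on $A_3$, which is contained in $Y_{\rm I}$. So the state $\tau$ on $XY_{\rm II}$ is obtained from the state $\om$ on $XY_{\rm I}$ by a channel acting on $Y_{\rm I}$ alone. By data processing,
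$$S(X|Y_{\rm I})_\om\leqslant S(X|Y_{\rm II})_\tau .$$
By Proposition \ref{prop:class} and (\ref{eq:AF}), we may replace $\tau$ by a mixture $\sum p_q\om_q$. The error tends to $0$ with $\ep$, uniformly in $R$ and $\delta$. Mixing three states increases a conditional entropy by at most $\ln3$. So, up to this error,
$$S(X|Y_{\rm I})_\om\leqslant\sum_qp_q\,S(X|Y_{\rm II})_{\om_q}+\ln3 .$$
Passing from $\om_q$ to $\om$ deforms $\Lambda_{\rm II}$ smoothly by $\bigo(R^{-2})$, and $X$ by a set of measure $\bigo(1/R)$. So (\ref{eq:neck}) applies to each term. Letting $R\to\infty$, then $\ep\to0$, then $\ell\to\infty$, we obtain
\begin{equation}\label{eq:upper}
2\gamma+a(\beta_2)-a(2\pi-\beta_2)\leqslant\ln3\qquad\forall\,\beta_2\in(0,2\pi).
\end{equation}

\section{Applications}

We can now prove the statements of the first section.

\begin{proof}[Proof of Theorem \ref{theo:main}]
By (\ref{eq:lower}) and (\ref{eq:upper}) with $\beta_2=\pi$, we have $\gamma=\ln\sqrt3$. Then (\ref{eq:upper}) gives $a(\theta)\leqslant a(2\pi-\theta)$ for all $\theta$, so equality holds. The side from which an angle is measured is therefore irrelevant. Theorem \ref{theo:shape} and Corollary \ref{cor:add} give, for every regular domain,
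$$S(R\Omega)=\alpha R\,|\partial\Omega|-\sum_ia(\theta_i)-b\ln\sqrt3+\op{o}(1).$$
The entropy of a disc is nonnegative and its constant term is negative, so $\alpha>0$. Finally, let $R=\sqrt{3N}$ and let the closure of $\Omega$ lie in the unit disc. By Theorem \ref{theo:limit} and (\ref{eq:AF}), $S_N(R\Omega)-S(R\Omega)$ is negligible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KP}]
In both combinations, each boundary arc appears with total coefficient zero. So does each corner, except at the center of the disc in the first one. There, an angle $\theta$ of one sector is paired with the angle $2\pi-\theta$ of the union of the other two, and they cancel by the symmetry of $a$. The numbers of boundary components add up to $3-3+1=1$ in the first combination, and to $1+1-2-2=-2$ in the second.
\end{proof}

\end{document}
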